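\documentclass{article}

\usepackage[a4paper]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\usepackage{enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pj}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\Hu}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\h}{\mathfrak h}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PSp}{\operatorname{PSp}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\eop}{\hspace*{\fill} $\Box$\par\medskip}

\theoremstyle{break}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
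\newtheorem{lem}[thm]{Lemma}

\begin{document}

\begin{center}
{\Large \bf Non-abelian theta constants \\[2mm]
and the bicanonical divisor of $\A_6$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{10mm}
\noindent
We determine the geometric meaning of the harmonic theta series of degree $6$ and weight $14$ of the Leech lattice, which generates the canonical ring of $\A_6$. It vanishes at the Prym--Tyurin variety of a $W(E_6)$-cover of the projective line if and only if an associated flat bundle of rank $5$ on a hyperelliptic curve of genus $11$ lies on the theta divisor. This gives a modular description of the unique bicanonical divisor of $\A_6$.

\vspace*{10mm}
\section{Introduction}

In small degrees the Siegel cusp forms of minimal slope, that is, of minimal ratio of weight to vanishing order at the boundary, have remarkable zero divisors. In degrees $2$ and $3$ they cut out the products of elliptic curves and the closure of the hyperelliptic locus. In degree $4$ the extremal form is Schottky's, and by Igusa \cite{I} and Freitag \cite{F2} its divisor is the closure of the Jacobian locus. In degree $5$ one obtains a component of the Andreotti--Mayer divisor \cite{FGSV}.

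In degree $6$ the extremal form was found by arithmetic means. Dittmann, Salvati Manni and Scheithauer \cite{DSS} showed by a computation of Fourier coefficients that a harmonic theta series $\theta$ of the Leech lattice is a non-zero cusp form of weight $14$ and vanishing order $2$. They deduced that $\A_6$ has non-negative Kodaira dimension. The divisor of $\theta$ is reduced and irreducible \cite{GIMS}. Recently Wang \cite{W} proved that $\theta$ has minimal slope and generates the canonical ring, so that the Kodaira dimension is $0$. The divisor of $\theta$ is therefore the only bicanonical divisor of $\A_6$, and it is the divisor which is contracted on the minimal model. It contains the products and the Prym varieties, but these have higher codimension. To our knowledge no description of its general point has been given.

We obtain such a description from the Weyl group $W$ of $E_6$. Let $X \to \Pj^1$ be a Galois cover with group $W$ whose local monodromies are $24$ reflections. Kanev \cite{K1,K2} attached to $X$ a principally polarized abelian sixfold $P(X)$, and Alexeev, Donagi, Farkas, Izadi and Ortega \cite{A1} proved that the general one arises in this way. The quotient of $X$ by the subgroup $\PSp_4(\F_3)$ of index $2$ is a hyperelliptic curve $Y$ of genus $11$. It has the theta characteristic $\kappa = 5g^1_2$, and Burkhardt's $5$-dimensional representation of $\PSp_4(\F_3)$ defines a flat bundle $\mathcal V$ on $Y$. We prove that
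\[  \theta(P(X)) = 0 \quad \Longleftrightarrow \quad H^0(Y, \mathcal V \otimes \kappa) \neq 0  \]
for every $X$, and that the two conditions define the same divisor on the Hurwitz space, multiplicities included (see Theorem \ref{main}). In this sense $\theta$ is a non-abelian theta constant. The varieties $P(X)$ which satisfy the condition are dense in the divisor of $\theta$ (see Theorem \ref{dense}).

The proof does not start from $\theta$. We show that the condition on the right defines a divisor, compute its class and take the norm of its equation down to $\A_6$. This produces a cusp form of slope at most $7$ without any use of the Leech lattice (see Theorem \ref{norm}). It also gives a geometric reason for the effectivity of the canonical class, whose pull-back to the Hurwitz space was studied in \cite{A1,A2}. Only in the last step do we use Wang's uniqueness theorem, which is so far available as a preprint.

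Our divisor is the locus where the bundle on $\Pj^1$ attached to the $10$-dimensional representation of $W$ is not balanced. For the symmetric groups, loci of this kind go back to Maroni. Their classes are computed in \cite{DP,GK}, and the bundles attached to arbitrary representations are studied in \cite{CVZ}. For $W$ the analogous loci for the representations of dimensions $6$ and $20$ occur in \cite{A1,A2}. The second of these papers also determines the Hodge classes of all irreducible representations.

Section 2 collects the known results that we need. In section 3 we compute Chern classes on a partial compactification of the Hurwitz space, and in section 4 we construct the theta divisor on it. Section 5 compares the divisors of this space with those of $\A_6$ and its boundary. The last section contains the main results.

\section{Siegel modular forms and Prym--Tyurin varieties}

In this section we fix the notation and state the results on which we rely. All varieties are defined over $\C$.\\[-2mm]

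Let $F$ be a non-zero Siegel modular form for $\Sp_{12}(\Z)$. Its vanishing order $m(F)$ is its order in $q = e^{2\pi i z_{66}}$. We denote by $\A_6'$ Mumford's partial compactification of $\A_6$ (see \cite{M,FC}). The boundary is a prime divisor. It parametrizes the extensions of principally polarized abelian fivefolds by the multiplicative group, and $q$ is a local equation at its general point. The modular forms of weight $k$ are the sections of the $k$-th power of the Hodge line bundle, the determinant of the cotangent space of the universal semi-abelian variety at the origin. At the general point of a prime divisor of $\A_6'$ the only automorphisms are $\pm 1$, so that the Hodge line bundle exists there on the coarse space. Tai \cite{T} proved the following (see also \cite{F1}, Satz III.5.24).

\begin{prp} \label{tai}
A non-zero modular form $F$ of degree $6$ and weight $7k$ with $m(F) \geq k$ defines a non-zero $k$-canonical form on a smooth projective model of $\A_6$.
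\end{prp}

Let $\Lambda$ be the Leech lattice. For $x, y \in (\Lambda \otimes \C)^6$ write $Q(x,y)$ for the matrix of inner products. By \cite{DSS} there is an $h$ with $Q(h,h) = 0$ such that
\[  \theta(Z) = \sum_{x \in \Lambda^6} \det(Q(x,h))^2 \, e^{\pi i \tr(Q(x,x)Z)}  \]
is a non-zero cusp form of weight $14$ with $m(\theta) = 2$. The next result is Theorem 1.1 in \cite{W}.

\begin{thm} \label{wang}
Let $F$ be a non-zero modular form of degree $6$ and weight $k$ with $m(F) > 0$. Then $k \geq 7m(F)$. If equality holds, then $F$ is a constant multiple of a power of $\theta$.
\end{thm}

We write $\h$ for the reflection representation of $W = W(E_6)$. An {\em $E_6$-cover} is a smooth connected Galois cover $f \! : X \to \Pj^1$ with group $W$ and $24$ branch points, all of whose local monodromies are reflections. We keep the line $\Pj^1$ fixed. Then the $E_6$-covers are parametrized by a variety $\Hu$ of dimension $24$ with an action of $\PGL_2$. It is finite and \'etale over the space of reduced divisors of degree $24$. A fibre consists of the tuples of reflections $(s_1, \ldots, s_{24})$ which generate $W$ and have product $1$, taken modulo conjugation. Since $W$ has trivial centre, there is a universal cover over $\Pj^1 \times \Hu$.

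The sheets of $C = X/W(D_5) \to \Pj^1$ correspond to the $27$ lines on a cubic surface. The incidence of lines defines a symmetric correspondence $I$ on $C$, and the endomorphism $\varphi = 1 - I$ of the Jacobian $J(C)$ satisfies $\varphi^2 = 6\varphi$. Its image is the Prym--Tyurin variety $P(X)$. It has dimension $6$, and if $\langle \, , \, \rangle$ is the intersection form of $C$, then $\Xi = \frac{1}{6} \langle \, , \, \rangle$ is a principal polarization on
\[  H_1(P(X),\Z) = \{ x \in H_1(C,\Z) \, | \, \varphi x = 6x \}  \]
(see \cite{K1,K2} and \cite{A1}, Section 1). The following statements are proved in \cite{K3} and \cite{A1}, respectively.

\begin{thm} \label{dominant}
The variety $\Hu$ is irreducible, and the map $P \! : \Hu \to \A_6$ is dominant.
\end{thm}

\noindent
Hence $K = \C(\Hu)^{\PGL_2}$ is a finite extension of $\C(\A_6)$.

For a representation $U$ of $W$ we define the vector bundle
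\[  E_U = (f_* \OO_X \otimes U)^W  \]
of rank $\dim(U)$ on $\Pj^1$. We use the same notation for degenerate covers and for flat families. The construction commutes with base change. The permutation representation on the $27$ lines is the sum of the trivial representation, $\h$ and a representation of dimension $20$, and $\varphi$ acts on the last two by $6$ and $0$. Therefore pull-back gives an isogeny from $P(X)$ to $\varepsilon J(X)$, where $\varepsilon \in \Q[W]$ is a primitive idempotent belonging to $\h$. In particular the Lie algebra of $P(X)$ is $H^1(\Pj^1, E_{\h})$.

The group $W$ has a unique irreducible representation $V$ of dimension $10$. It is induced from either of the two $5$-dimensional irreducible representations of the rotation subgroup $W^+ \cong \PSp_4(\F_3)$ (see \cite{Fr,At}). The curve $Y = X/W^+$ is a double cover of $\Pj^1$ with $24$ branch points, and $X \to Y$ is \'etale. So a $5$-dimensional irreducible representation defines a flat bundle $\mathcal V$ on $Y$ with direct image $E_V$. The pull-back $\kappa$ of $\OO(5)$ is a theta characteristic of $Y$, and
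\begin{equation} \label{hyp}
H^0(Y, \mathcal V \otimes \kappa) = H^0(\Pj^1, E_V(5)) \, .
\end{equation}

\section{Chern classes on the Hurwitz space}

In this section we allow two branch points to collide and compute the determinant of the cohomology of the bundles $E_U(m)$.\\[-2mm]

Let $\mathcal U \subset \Pj^{24}$ be the set of effective divisors of degree $24$ on $\Pj^1$ with at least $23$ distinct points, and let $\Hu'$ be the normalization of $\mathcal U$ in the function field of $\Hu$. Near a point of $\Hu' \setminus \Hu$ we number the branch points so that the first two collide. The order $e$ of $s_1s_2$ is $1$, $2$ or $3$. Accordingly $\Hu' \setminus \Hu$ is the disjoint union of three reduced divisors $D_1$, $D_2$ and $D_3$.

\begin{lem} \label{generate}
If $s_1 \neq s_2$, then $s_3, \ldots, s_{24}$ generate $W$.
\end{lem}

\pf
The reflection group $W'$ generated by $s_3, \ldots, s_{24}$ contains $s_1s_2$. The fixed space of this element has codimension $2$, so it is a product of two reflections of $W'$ (\cite{C}, Lemma 2). Their roots lie in the plane spanned by the roots of $s_1$ and $s_2$. The roots of $E_6$ in this plane form a system of type $A_1^2$ or $A_2$, whose Weyl group is generated by any two distinct reflections. Hence $s_1, s_2 \in W'$. \eop

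In suitable local coordinates the two colliding points are given by $t^2 = u$. A loop around $u = 0$ replaces $(s_1,s_2)$ by $(s_1s_2s_1,s_1)$. The orbit of the tuple has length $e$, and by the lemma this remains true modulo conjugation. Thus $\Hu'$ is smooth and $D_e$ has a local equation $v$ with $u = v^e$. Let $\eta$ be the pull-back of the hyperplane class of $\Pj^{24}$. The discriminant has degree $46$, so that
\begin{equation} \label{disc}
46 \eta = D_1 + 2D_2 + 3D_3 \, .
\end{equation}

We extend the universal cover by normalization to a finite map $f \! : \X \to \Pj^1 \times \Hu'$. Near the point of collision the branch divisor is $t^2 = v^e$. The local fundamental group of its complement is generated by the two loops with monodromies $s_1$ and $s_2$. Hence, up to a smooth factor, $f$ is locally induced from the map
\begin{equation} \label{local}
(x,y) \mapsto (t,v) = \big( (x^e + y^e)/2, \, xy \big) \, ,
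\end{equation}
which is the quotient by the dihedral group $\langle s_1,s_2 \rangle$ of order $2e$. It follows that $\X$ is smooth, that $f$ is flat and that $\X \to \Hu'$ is a family of connected nodal curves. The reflections which fix a node interchange its two branches.

Let $U$ be a representation of $W$ of dimension $d$ with character $\chi$. We name the conjugacy classes as in \cite{C} and put
\[  n_1 = \frac{d - \chi(A_1)}{2} \, , \qquad n_2 = \frac{d - \chi(2A_1)}{4} \, , \qquad n_3 = \frac{d - \chi(A_2)}{3} \, . \]
Then $n_1$ is the multiplicity of the eigenvalue $-1$ of a reflection. For $e = 2,3$ the sign character of $\langle s_1,s_2 \rangle$ has multiplicity $n_1 - n_e$ in $U$, and for $e = 3$ the $2$-dimensional representation has multiplicity $n_3$. Let $\pi \! : \Pj^1 \times \Hu' \to \Hu'$ be the projection. For $m = 0$ the next formula gives the Hodge classes considered in \cite{A2}.

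\begin{prp} \label{grr}
For every integer $m$ we have
\[  c_1 \big( R\pi_* E_U(m) \big) = \frac{(11-m) n_1}{2} \, \eta - \frac{n_2}{4} D_2 - \frac{n_3}{3} D_3  \]
in $\Pic(\Hu') \otimes \Q$.
\end{prp}

\pf
The fixed locus of a reflection $s$ is a smooth divisor $R_s \subset \X$. Put $R = \sum_s R_s$. For $e = 2,3$ let $S_e \subset \X$ be the locus of points with stabilizer of order $2e$. It has codimension $2$. There is an exact sequence
\[  0 \to f^*E_U \to \OO_{\X} \otimes U \to \bigoplus_s \OO_{R_s} \otimes (U/U^s) \to \mathcal Q \to 0  \]
with $\mathcal Q$ supported on $S_2 \cup S_3$. Indeed, outside this set $f$ is locally induced from a cover of degree at most $2$, where the assertion is clear, and both $f^*E_U$ and the kernel of the middle map are reflexive.

We compute the length of $\mathcal Q$ along $S_e$ in the model (\ref{local}), in which the $R_s$ are $e$ lines through the origin of a plane. A character of the dihedral group other than the sign character contributes nothing. The sign character contributes the $\delta$-invariant of the union of the lines, which is $1$ for $e = 2$ and $3$ for $e = 3$. For the $2$-dimensional representation the map has a cokernel of dimension $1$ in degree $0$. In degree $1$ it is a map $\C^4 \to \C^3$ whose kernel consists of the endomorphisms of the plane preserving the three lines, that is, of the scalars. So it is surjective in degree $1$, and multiplication by a general linear form shows the same in all higher degrees. Hence the lengths are $n_1 - n_2$ and $3(n_1 - n_3) + n_3$.

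Since $R^2 = \sum_s R_s^2 + 2S_2 + 6S_3$, we obtain $c_1(f^*E_U) = -n_1R$ and
\[  \ch_2(f^*E_U) = \frac{n_1}{2} \sum_s R_s^2 + (n_1 - n_2) S_2 + (3n_1 - 2n_3) S_3 = \frac{n_1}{2} R^2 - n_2 S_2 - 2n_3 S_3 \, . \]
Let $\sigma$ be the class of a point of $\Pj^1$. The branch divisor has class $B = 24\sigma + \eta$, and $f^*B = 2R$. Furthermore $\pi_* f_* S_e = \frac{|W|}{2e} D_e$. Applying $\pi_* f_*$ and dividing by $|W|$ we find
\[  \pi_* \ch_2(E_U) = 6 n_1 \eta - \frac{n_2}{4} D_2 - \frac{n_3}{3} D_3 \, , \qquad \pi_* \big( \sigma \, c_1(E_U) \big) = - \frac{n_1}{2} \, \eta \, . \]
By the Grothendieck--Riemann--Roch theorem the class in question is the first expression plus $m+1$ times the second. \eop

The proof also shows that $E_U$ has degree $-12n_1$ on $\Pj^1$.

The fibres of $\X$ are connected and reduced, so $R^1\pi_* E_{\h}$ is a vector bundle of rank $6$. Let $L$ be the dual of its determinant. On $\Hu$ this is the pull-back of the Hodge line bundle under $P$. For $\h$ we have $n_1 = n_2 = n_3 = 1$, and the class of $L$ is
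\begin{equation} \label{hodge}
\lambda = \frac{11}{2} \, \eta - \frac{1}{4} D_2 - \frac{1}{3} D_3 \, .
\end{equation}

\section{The theta divisor}

In this section we show that the bundle $E_V$ of a general cover is balanced. The remaining covers form a divisor, whose class we determine.\\[-2mm]

Let $W_4 \subset W$ be the Weyl group of the subsystem $D_4 = \{ \pm e_i \pm e_j \}$ of the Dynkin diagram, and let $\C^4$ be its reflection representation. We regard the $2$-dimensional irreducible representation $M$ of $\mathfrak S_3$ as a representation of $W_4$ by means of $W_4 \to \mathfrak S_4 \to \mathfrak S_3$. The characters of $V$ and $M$ vanish on the elements of determinant $-1$. On the other elements of $W_4$ the characters are as follows (see \cite{Fr,At} for the last row).
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|rrrrrr}
     & 1 & 2A_1 & A_2 & 4A_1 & D_4(a_1) & D_4 \\ \hline
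\C^4 & 4 & 0 & 1 & -4 & 0 & -1 \\
M    & 2 & 2 & -1 & 2 & 2 & -1 \\
V    & 10 & 2 & -2 & -6 & 2 & 0
\end{array}
\]
Hence $(n_1,n_2,n_3) = (5,2,4)$ for $V$, and
\[  V \cong M \oplus (\C^4 \otimes M)  \]
as a representation of $W_4$. Let $r_1, \ldots, r_4$ be the reflections in the roots
\[  e_1 - e_2, \quad e_3 - e_4, \quad e_2 - e_3, \quad e_1 + e_4 \, . \]
They generate $W_4$.

\begin{lem} \label{det}
Consider the $20$ linear conditions
\[  F(a) \in V^{r_1}, \quad F(b) \in V^{r_2}, \quad F(c) \in V^{r_3}, \quad F(d) \in V^{r_4}  \]
on a polynomial $F \in V[t]$ of degree at most $1$. Their determinant is a non-zero constant multiple of
\[  (a-b)^3 (c-d)^3 (a-c)(a-d)(b-c)(b-d) \, . \]
\end{lem}

\pf
The reflections $r_1,r_2$ act on $M$ by the same involution $\rho$, and $r_3,r_4$ act by another one, $\rho'$. Choose a basis $x,y$ of $M$ with $\rho x = x$, $\rho' y = y$ and $\rho y = \rho' x = -x-y$. On the summand $M$ the conditions say that the $y$-coordinate vanishes at $a,b$ and the $x$-coordinate at $c,d$. This contributes the factor $(a-b)(c-d)$.

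On the other summand write $F = \sum_i e_i \otimes F_i$. At each of the four points the two $F_i$ whose index does not occur in the root must be fixed by the corresponding involution. These eight conditions mean that
\begin{align*}
F_1 &= \alpha_1 (t-c) x + \beta_1 (t-b) y \, , & F_2 &= \alpha_2 (t-d) x + \beta_2 (t-b) y \, , \\
F_3 &= \alpha_3 (t-d) x + \beta_3 (t-a) y \, , & F_4 &= \alpha_4 (t-c) x + \beta_4 (t-a) y \, ,
\end{align*}
and they contribute a constant factor. The remaining conditions are
\[  F_2(a) = \rho F_1(a), \quad F_4(b) = \rho F_3(b), \quad F_3(c) = \rho' F_2(c), \quad F_4(d) = -\rho' F_1(d) \, . \]
The $y$-coordinates of the first two and the $x$-coordinates of the last two read
\[  (a-b)(\beta_1 + \beta_2) = (a-b)(\beta_3 + \beta_4) = (c-d)(\alpha_2 + \alpha_3) = (c-d)(\alpha_1 - \alpha_4) = 0 \, . \]
They contribute $(a-b)^2(c-d)^2$ and eliminate $\beta_2, \beta_4, \alpha_3, \alpha_4$. The other four coordinates give a system for $\alpha_1, \alpha_2, \beta_1, \beta_3$ with determinant
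\[
\det \begin{pmatrix}
a-c & d-a & b-a & 0 \\
b-c & b-d & 0 & b-a \\
0 & c-d & c-b & c-a \\
d-c & 0 & b-d & d-a
\end{pmatrix}
= 4(a-c)(a-d)(b-c)(b-d) \, .
\]
This proves the lemma. \eop

We now build covers from small clusters of branch points. The degeneration to twelve pairs which underlies the construction was also used in \cite{A1}.

By a {\em piece} we mean a $W$-cover of $\Pj^1$, possibly disconnected or nodal, which is unramified over $\infty$, together with a point over $\infty$. This point identifies $E_V$ with $V \otimes \OO$ near $\infty$. Let $N$ be a diagonalizable endomorphism of $V$ whose eigenvalues are non-negative integers. We say that the piece has {\em exponent} $N$ if $E_V$ has a basis over $\C$ whose matrix near $\infty$ is of the form $(1 + O(1/t)) \, t^N$. For example, a piece with $E_V \cong \OO(-k)^{10}$ has the scalar exponent $k$.

Suppose we are given pieces with exponents $N_j$ and distinct points $p_j \in \C$. For small $\tau \neq 0$ we replace the trivial $W$-cover over a fixed small disc around $p_j$ by the $j$-th piece in the coordinate $(t - p_j)/\tau$. The result is a new piece, whose monodromy group is generated by those of the given ones. Multiply the $j$-th basis by $\tau^{N_j}$. Then the new bundle $E_V$ has the transition matrices
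\[  (1 + O(\tau)) \, (t - p_j)^{N_j}  \]
near the boundary circles. These bundles therefore extend to a holomorphic family over $\tau = 0$. The limit is the subsheaf of $V \otimes \OO$ generated near $p_j$ by the columns of $(t - p_j)^{N_j}$, and it has degree $-\sum_j \tr(N_j)$. If the limit is isomorphic to $\OO(-k)^{10}$, then by semicontinuity so is $E_V$ for small $\tau$.

\begin{prp} \label{balanced}
We have $E_V \cong \OO(-6)^{10}$ at the general point of $\Hu$ and at the general point of every component of $D_2$ and $D_3$.
\end{prp}

\pf
For a reflection $s$ consider the piece induced from the double cover $z^2 = t^2 - 1$ with group $\langle s \rangle$. It has exponent $(1-s)/2$. We glue the pieces for $r_1, \ldots, r_4$ at four distinct points $a,b,c,d$. The limit bundle has degree $-20$, and by Lemma \ref{det} its twist by $\OO(1)$ has no sections. So it is $\OO(-2)^{10}$. We obtain a smooth piece with $8$ branch points, monodromy group $W_4$ and exponent $2$. The same works for the conjugates of $W_4$. Now $W_4$ contains four of the six simple reflections, and each of the other two lies in a conjugate of $W_4$. Gluing three pieces for these three groups gives an $E_6$-cover with $E_V \cong \OO(-6)^{10}$. As $\Hu$ is irreducible, the first statement follows.

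Let $e = 2$ or $3$. We claim that $D_e$ is irreducible. The pairs of reflections $(s_1,s_2)$ with product of order $e$ form one conjugacy class, and $s_2s_1$ is a Coxeter element of a parabolic subgroup. By \cite{DL}, two reflection factorizations of such an element are braid equivalent if they generate the same group and have the same multiset of conjugacy classes in that group. By Lemma \ref{generate} this applies to the factorizations $s_2s_1 = s_3 \cdots s_{24}$, which proves the claim. It remains to find one suitable point of $D_e$.

Put $(s,s') = (r_1,r_2)$ if $e = 2$ and $(s,s') = (r_1,r_3)$ if $e = 3$. The cover of $\Pj^1$ with group $\langle s,s' \rangle$ and three branch points with monodromies $ss'$, $s'$, $s$ is a rational curve. Identifying the two points over the first branch point gives a node as in (\ref{local}). For the resulting curve $H^0(\OO)$ is the trivial character and $H^1(\OO)$ is the sign character. Hence the bundles of these characters are $\OO$ and $\OO(-2)$, and the bundles of the other irreducible representations are sums of copies of $\OO(-1)$. Write $V = V_0 \oplus V_1 \oplus V_2$ as a representation of $\langle s,s' \rangle$, where $V_0$ and $V_2$ are the isotypic parts of the trivial character and of the sign character. The induced piece has the exponent $N$ which acts on $V_k$ by $k$.

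Let $p,p'$ be the points belonging to $s,s'$ in Lemma \ref{det}. The conditions at these points say that the $V_2$-component of $F$ vanishes at $p$ and $p'$. They also impose $\dim(V_1)$ conditions on the $V_1$-component, which for $p = p'$ say that it vanishes at $p$. So if we divide the determinant by $(p-p')^{\dim(V_2)}$ and set $p' = p$, we obtain the determinant of the system in which these conditions are replaced by $F \in (t-p)^N V[t]$. Since $\dim(V_2) = n_1 - n_e$ is $3$ for $e = 2$ and $1$ for $e = 3$, this determinant is non-zero by Lemma \ref{det}. Thus we can use the nodal piece in place of the two pieces for $s$ and $s'$ in the first group of four. The construction then yields a cover with one collision and $E_V \cong \OO(-6)^{10}$. Smoothing it by (\ref{local}) shows that it is a fibre of $\X$ over $D_e$. \eop

The bundle $E_V(5)$ has rank $10$ and degree $-10$ on $\Pj^1$, so its Euler characteristic is $0$. Locally on $\Hu'$ the complex $R\pi_* E_V(5)$ is therefore represented by a square matrix, which is generically invertible by Proposition \ref{balanced}. The determinants of these matrices define an effective $\PGL_2$-invariant divisor $\Theta$ on $\Hu'$ of class $-c_1(R\pi_* E_V(5))$. We call it the {\em theta divisor}. Its support consists of the covers with $H^0(\Pj^1, E_V(5)) \neq 0$.

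\begin{thm} \label{class}
We have $\Theta = 14 \lambda - 2 D_1$ in $\Pic(\Hu') \otimes \Q$.
\end{thm}

\pf
Proposition \ref{grr} gives
\[  \Theta = -15 \eta + \frac{1}{2} D_2 + \frac{4}{3} D_3 \, . \]
By (\ref{hodge}) and (\ref{disc}) we have
\[  14 \lambda - 2 D_1 = \Big( 77 \eta - \frac{7}{2} D_2 - \frac{14}{3} D_3 \Big) - \big( 92 \eta - 4 D_2 - 6 D_3 \big) \, , \]
which is the same class. \eop

\section{The Prym--Tyurin map in codimension one}

In this section we show that every divisor lying over a divisor of $\A_6'$ is visible on $\Hu'$. For the boundary divisors of the space of admissible covers the corresponding facts are contained in \cite{A1,A2}. We need them for all valuations and give a direct proof.\\[-2mm]

\begin{prp} \label{valuation}
Let $S$ be a prime divisor of $\A_6'$ and $w$ an extension of its valuation to $K$.
\begin{enumerate}[(i)]
\item Up to a positive factor, $w$ is the order along a $\PGL_2$-invariant prime divisor $T$ of $\Hu'$.
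\item A generator of the Hodge line bundle at the generic point of $S$ pulls back to a generator of $L$ at the generic point of $T$.
\item $T$ lies in $D_1$ if and only if $S$ is the boundary. In this case $q$ has order $1$ along $T$.
\end{enumerate}
\end{prp}

\pf
(i) Let $k$ be an algebraic closure of the residue field of $w$. After a finite extension of the valuation ring, the Prym--Tyurin variety has semi-abelian reduction $G$ over $k$. This represents the geometric generic point of $S$. Finite subgroups and polarizations do not change under extensions of algebraically closed fields of characteristic $0$. As $\dim(S) = 20$, we conclude:
\begin{quote}
$(*)$ \ No semi-abelian variety isogenous to $G$ is defined over an algebraically closed subfield of $k$ of transcendence degree less than $20$ over $\C$.
\end{quote}
The abelian part of $G$ is simple. If $S$ is the boundary, it is the generic abelian fivefold. Otherwise this follows from $(*)$, because a product of total dimension $6$ has at most $16$ moduli.

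After a further extension the cover specializes to an admissible $W$-cover $X_0 \to \Gamma$ of a stable curve of genus $0$ with $24$ marked points \cite{HM}, and $G$ is isogenous to $\varepsilon \Pic^0(X_0)$. For a component $\Gamma_j$ of $\Gamma$ let $X_j$ be the normalization of its inverse image. The abelian part of $G$ is isogenous to the product of the $\varepsilon \Pic^0(X_j)$. Hence only one factor is non-zero, say that of $\Gamma_1$. The extension of this factor by the toric part is given by divisors on $X_1$ supported over the nodes of $\Gamma$. Moreover $X_1 \to \Gamma_1$ is branched only over the special points, that is, the marked points and the nodes. So $G$ is defined up to isogeny over the algebraic closure of the field generated by the cross ratios of the special points of $\Gamma_1$. By $(*)$ this field has transcendence degree $20$, and there are at least $23$ special points.

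Every node on $\Gamma_1$ cuts off at least two marked points. Thus either $\Gamma = \Gamma_1$, or $\Gamma$ has one more component, which carries exactly two marked points. Contracting this component we see that the branch divisor specializes to a point of $\mathcal U$. The points of $\mathcal U$ are stable for $\PGL_2$, and $\Hu' \to \mathcal U$ is finite. Hence $w$ has a centre on the normal variety $\Hu'/\PGL_2$. This centre has dimension $20$, so it is a divisor.

(ii) From now on let $X_0$ be the fibre of $\X$ over the geometric generic point of $T$. The relative $\Pic^0$ of the nodal family $\X$ is semi-abelian. Over the local ring of $T$ its $\varepsilon$-part is isogenous to the semi-abelian model of the Prym--Tyurin variety. In characteristic $0$ an isogeny identifies the Lie algebras, so the Lie algebra of this model is $R^1\pi_* E_{\h}$.

(iii) The divisor $S$ is the boundary if and only if $G$ has a non-trivial toric part. This is not the case if $T$ meets $\Hu$. Suppose that $T \subset D_e$ and put $W' = \langle s_3, \ldots, s_{24} \rangle$. In the chain complex of the dual graph of $X_0$, the space of $1$-chains is induced from the sign character of $\langle s_1,s_2 \rangle$ and the space of $0$-chains from the trivial character of $W'$. The toric rank of $G$ is the multiplicity of $\h$ in the first homology of this graph. For $e = 2,3$ the sign character does not occur in $\h$, so the rank is $0$. For $e = 1$ it is $1 - \dim(\h^{W'})$.

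Let $e = 1$. The normalization of $X_0$ is branched only over the $22$ simple points of the branch divisor. If $G$ were abelian, it would depend only on these points, contrary to $(*)$. Hence $S$ is the boundary and $W'$ has rank $6$. Suppose that the reflection group $W'$ is reducible. Then the abelian part of $G$ is isogenous to a product with one factor for each irreducible component of $W'$, and only one factor is non-zero. Up to isogeny $G$ then depends only on the double point and on the branch points whose reflections belong to this component. These are at most $22$ points, which again contradicts $(*)$. So $W'$ is irreducible. The orders of $W(A_6)$ and $W(D_6)$ do not divide $|W| = 2^7 \cdot 3^4 \cdot 5$, and it follows that $W' = W$.

It remains to compute the monodromy around $T$. The reflection $s_1 = s_2$ interchanges the lines $a_j$ and $b_j$ of a double six. The segment joining the two colliding branch points lifts on these sheets to six disjoint circles $\gamma_j$ in $C$, oriented as $a_j - b_j$. The monodromy on $H_1(C,\Z)$ is the product of the Dehn twists along the $\gamma_j$. The line $a_j$ meets the $b_i$ with $i \neq j$, the line $b_j$ meets the $a_i$ with $i \neq j$, and both meet the same five further lines. Hence
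\[  \varphi \gamma_j = \gamma_1 + \ldots + \gamma_6 =: \gamma  \]
for all $j$. As $\varphi$ is self-adjoint, we have $\langle x,\gamma_j \rangle = \Xi(x,\gamma)$ for $x \in H_1(P(X),\Z)$. The monodromy on this lattice is therefore
\[  x \mapsto x \pm \Xi(x,\gamma) \gamma \, . \]
Since $W'$ is transitive on the $27$ lines, the complement of the six circles in $C$ is connected. So there is a cycle $\beta$ with $\langle \beta,\gamma_1 \rangle = 1$ and $\langle \beta,\gamma_j \rangle = 0$ for $j > 1$. Then $\Xi(\varphi\beta,\gamma) = \langle \beta,\gamma \rangle = 1$, and $\gamma$ is primitive. In a suitable symplectic basis the monodromy thus changes $z_{66}$ by $1$, so that $q$ has a simple zero along $T$. \eop

\section{The zeros of $\theta$}

In this section we pass from the theta divisor to modular forms and identify it with the divisor of $\theta$.\\[-2mm]

By Theorem \ref{class} there are a positive integer $m$ and a section $\Psi$ of $L^{14m}$ on $\Hu'$ with
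\[  \dv(\Psi) = m (\Theta + 2 D_1) \, . \]
This divisor is invariant under $\PGL_2$, so $g^*\Psi/\Psi$ is an invertible function on $\PGL_2 \times \Hu'$. The invertible regular functions on $\PGL_2$ are constant. Hence $\Psi$ is invariant.

Choose a non-zero meromorphic modular form $F$ of weight $14m$. Then $\Psi/P^*F$ is an element of $K$. Let $n$ be the degree of $K$ over $\C(\A_6)$, and let $z^n + c_1 z^{n-1} + \ldots + c_n$ be the characteristic polynomial of this element. Then
\[  F_j = c_j F^j  \]
is a meromorphic modular form of weight $14mj$ which does not depend on $F$.

\begin{thm} \label{norm}
The $F_j$ are holomorphic and vanish to order at least $2mj$ at the boundary. The form $F_n$ is non-zero.
\end{thm}

\pf
Let $S$ be a prime divisor of $\A_6'$. We choose $F$ with order $0$ along $S$ if $S$ is not the boundary, and with order $2m$ if it is. By Proposition \ref{valuation} we have $w(\Psi/P^*F) \geq 0$ for every valuation $w$ of $K$ over $S$. So $\Psi/P^*F$ is integral over the local ring of $S$, and the $c_j$ lie in this ring. Hence $F_j$ has no poles on the Siegel upper halfspace and has the stated order at the boundary. Finally $c_n$ is up to sign the norm of a non-zero element. \eop

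So far we have used neither $\theta$ nor Theorem \ref{wang}. Together with Proposition \ref{tai} the form $F_n$ thus gives a second proof of the result of \cite{DSS} that $\A_6$ has non-negative Kodaira dimension. We now come to the main result.

\begin{thm} \label{main}
The section $P^*\theta$ of $L^{14}$ has divisor $\Theta + 2D_1$ on $\Hu'$. In particular the following statements are equivalent for every $E_6$-cover $X$.
\begin{enumerate}[(i)]
\item $\theta$ vanishes at the period matrices of $P(X)$.
\item The bundle $E_V$ is not isomorphic to $\OO(-6)^{10}$.
\item $H^0(Y, \mathcal V \otimes \kappa) \neq 0$.
\end{enumerate}
\end{thm}

\pf
By Theorems \ref{norm} and \ref{wang} each $F_j$ is a constant multiple of $\theta^{mj}$. If we take $F = \theta^m$, then all the $c_j$ are constant. Hence $\Psi/P^*\theta^m$ is algebraic over $\C$ and therefore a non-zero constant. This gives the divisor of $P^*\theta$. The equivalences follow from the definition of $\Theta$ and (\ref{hyp}). \eop

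The covers in $D_1$ whose $22$ remaining reflections generate a group of type $D_5$ map onto a dense subset of the Prym locus \cite{A1}. So the coefficient of $D_1$ agrees with the fact, proved in \cite{W}, that $\theta$ has order $2$ along this locus.

Theorem \ref{main} accounts for the whole divisor of $\theta$.

\begin{thm} \label{dense}
The zero set of $\theta$ in $\A_6$ is the closure of the set of Prym--Tyurin varieties of the $E_6$-covers with $H^0(Y, \mathcal V \otimes \kappa) \neq 0$.
\end{thm}

\pf
One inclusion is contained in Theorem \ref{main}. Conversely, let $S$ be a component of the zero set and $T$ a divisor over $S$ as in Proposition \ref{valuation}. Then $P^*\theta$ vanishes along $T$, and $T$ does not lie in $D_1$. Hence $T$ is a component of $\Theta$. By Proposition \ref{balanced} it does not lie in $D_2$ or $D_3$. So $T$ meets $\Hu$, and $P(T \cap \Hu)$ is dense in $S$. \eop

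Read in the other direction, Theorem \ref{main} is a statement about covers.

\begin{cor}
Suppose that two $E_6$-covers have isomorphic polarized Prym--Tyurin varieties. If $E_V \cong \OO(-6)^{10}$ for one of them, then the same holds for the other.
\end{cor}

\end{document}
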